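\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{notation}[thm]{Notation}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\gr}{gr}

\begin{document}

\title{Weyl algebras with infinitely many real forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for every $n\geq6$, the $n$-th complex Weyl algebra has infinitely many real forms, no two of which are Morita equivalent, and infinitely many pairwise non-conjugate $*$-structures.
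\end{abstract}

\maketitle

\section*{Introduction}

The Weyl algebra $A_n(F)$ over a field $F$ of characteristic zero is the algebra of differential operators with polynomial coefficients in $n$ variables. A \emph{form} of it is an $F$-algebra which becomes isomorphic to $A_n$ over an algebraic closure of $F$. When $F=\R$ we speak of a \emph{real form} of $A_n(\C)$. Weyl algebras are central simple, and in finite dimension such algebras do have nontrivial forms: the quaternions are a real form of $M_2(\C)$. Whether a Weyl algebra can have a nontrivial form is the noncommutative counterpart of the problem of separable forms of affine space \cite{Ka75,Kr96}.

Kambayashi \cite{Ka75} deduced from the amalgamated product structure of $\Aut(\A^2)$ that all separable forms of the plane are trivial. The same argument applies to $A_1$, whose automorphism group has a similar structure \cite{Di68,ML84}, see \cite[\S1.1]{BK05}. No such description is available in higher rank. The commutative problem is listed as open in dimension $\geq3$ in \cite{Sa26}, and we know of no earlier nontrivial form of any $A_n$ over any field of characteristic zero. Our main result provides infinitely many.

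\begin{thm}\label{thm:1}
For every $n\geq6$ there exist $\Q$-algebras $B_d$, indexed by the odd integers $d\geq1$, with the following properties:

a) $B_1\simeq A_n(\Q)$, and $B_d\otimes\Q(i)\simeq A_n(\Q(i))$ for every $d$.

b) For every formally real field $F$, no two of the $F$-algebras $B_d\otimes F$ are Morita equivalent.

In particular, $A_n(\C)$ has infinitely many pairwise non-isomorphic real forms.
\end{thm}

The algebra $B_d$ is the ring of differential operators on a form $Y_d$ of $\A^n$ whose real locus has fundamental group $\Z/d\Z$. We obtain $Y_d$ by an affine modification \cite{KZ99} along the graph of a self-map of the one-sheeted hyperboloid. This map, a Chebyshev map like those used on spheres by Wood \cite{Wo68}, has degree $d$ on real points but can be untwisted over $\Q(i)$. Modifications along real centers with nontrivial topology were used by Asanuma \cite{As99} to produce non-linearizable actions. The technique of separating infinitely many real forms by a topological invariant which is lost over $\C$ appears in work of Dubouloz, Freudenburg and Moser-Jauslin \cite{DFM18}.

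The difficulty is to recover $\pi_1(Y_d(\R))$ from the ring $B_d$. This ring has no points, and its isomorphisms need not respect the order filtration. Reduction modulo $p$, as in the work of Belov-Kanel--Kontsevich \cite{BK05} and Tsuchimoto \cite{Ts05}, turns a Morita equivalence into isomorphisms of cotangent bundles over finite fields. By itself this says nothing about real points. We prove that these isomorphisms have a limit whose coefficients are algebraic numbers. If the primes are chosen so that their Frobenius element is complex conjugation, then this limit is real.

The existence of such a classical limit is a weak version of the conjectures of \cite{BK05}. Much stronger statements are the subject of preprints by Dodd \cite{Do15} and by Kanel-Belov, Elishev and Yu \cite{KEY18}, which identify the Picard group, respectively the automorphism group, of $A_n(\C)$ with the group of polynomial symplectomorphisms. We do not use them. Instead we give a short direct proof of the statement we need, including its compatibility with complex conjugation.

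The method also applies to the other usual notion of reality for an algebra of operators. A \emph{$*$-structure} on a complex algebra is an antilinear anti-automorphism of order two, the standard one on $A_n(\C)$ being the formal adjoint.

\begin{thm}\label{thm:2}
For every $n\geq6$, the algebra $A_n(\C)$ carries infinitely many $*$-structures which are pairwise non-conjugate under $\Aut(A_n(\C))$.
\end{thm}

Both questions remain open for $2\leq n\leq5$.

Section 1 collects the facts we use about invertible bimodules and about Weyl algebras in positive characteristic. The forms of affine space are constructed in Section 2 and the classical limit in Section 3. The two are combined in Section 4 to prove Theorem \ref{thm:1}. Section 5 describes the algebras $B_d$ explicitly and contains the proof of Theorem \ref{thm:2}.

\section{Preliminaries}

We denote by $K\subset\C$ the field of algebraic numbers and by $c$ complex conjugation, and we put $K_0=K\cap\R$. By Tarski's transfer principle, a finite system of polynomial equations over $\Q$ which has a solution in a formally real field has one in $K_0$.

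\subsection{Weyl algebras and their symbols}\label{sub:symbols}

For a commutative ring $R$, the algebra $A_n(R)$ has generators $x_1,\dots,x_n,\partial_1,\dots,\partial_n$ and relations $[\partial_i,x_j]=\delta_{ij}$, $[x_i,x_j]=[\partial_i,\partial_j]=0$. Its associated graded algebra for the order filtration is the polynomial ring $P_n(R)=R[x,\xi]$, with Poisson bracket $\{\xi_i,x_j\}=\delta_{ij}$. We write $\Symp_n(R)$ for the group of $R$-algebra automorphisms of $P_n(R)$ which preserve the bracket. A linear form $\ell\in P_n(R)$ has an obvious lift $\hat\ell\in A_n(R)$. Automorphisms of $R$ act on both algebras through the coefficients.

An $R$-algebra automorphism $\alpha$ of $R[x]$ extends to $A_n(R)$ by sending a derivation $v$ of $R[x]$ to $\alpha v\alpha^{-1}$. This extension preserves the order filtration, so it induces an element of $\Symp_n(R)$. We denote all three automorphisms by $\alpha$. Finally, $\tau$ is the $R$-linear anti-automorphism of $A_n(R)$ given by $x_i\mapsto x_i$, $\partial_i\mapsto-\partial_i$, and $\varepsilon$ is the automorphism of $P_n(R)$ given by $x_i\mapsto x_i$, $\xi_i\mapsto-\xi_i$.

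\subsection{Invertible bimodules}

The ground ring is always required to act centrally on bimodules. Two algebras $B$ and $B'$ are \emph{Morita equivalent} if there is an invertible $(B,B')$-bimodule $M$. Such an $M$ is faithful, finitely generated and projective on each side, and each of the two algebras is the full commutant of the other. The isomorphism classes of invertible $(B,B)$-bimodules form a group $\Pic(B)$ under tensor product. There is a homomorphism $\Aut(B)\to\Pic(B)$, $\gamma\mapsto[\gamma]$, where $[\gamma]$ is $B$ with its right action twisted by $\gamma$.

\begin{lem}\label{lem:spread}
Let $B$ and $B'$ be finitely presented algebras over a commutative ring $\Lambda$, and let $R$ be a filtered union of commutative $\Lambda$-algebras $R_i$. Every invertible $(B\otimes R,B'\otimes R)$-bimodule is obtained by base change from an invertible bimodule over some $R_i$. Two such models become isomorphic over some larger $R_j$.
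\end{lem}

\begin{proof}
A bimodule which is finitely generated and projective on the left is described by an idempotent matrix together with one matrix for each generator of the algebra acting on the right, subject to finitely many equations. Tensor products of such bimodules are of the same kind, and their homomorphisms are matrices subject to finitely many equations. So a bimodule, its inverse, and any finite set of isomorphisms between tensor products of these involve only finitely many elements of $R$.
\end{proof}

\subsection{Positive characteristic}\label{sub:charp}

Let $k$ be a perfect field of characteristic $p>2$. The center of $A_n(k)$ is the polynomial ring in the $x_i^p$ and $\partial_i^p$. We identify it with $P_n(k)$ by the ring isomorphism $\theta$ defined by
\[
\theta(\lambda)=\lambda^p\quad(\lambda\in k),\qquad\theta(x_i)=x_i^p,\qquad\theta(\xi_i)=\partial_i^p .
\]
Clearly $\theta$ commutes with automorphisms of $k$, and $\tau\theta=\theta\varepsilon$. We use the following standard facts.

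\begin{enumerate}
\item For every linear form $\ell$, one has $\theta(\ell)=\hat\ell^{\,p}$. Indeed, $(a+b)^p=a^p+b^p$ when $[a,b]$ is central and $p>2$.
\item If $v=\sum f_i\partial_i$ with $f_i\in k[x]$, then $\theta(\sum f_i\xi_i)=v^p-v^{[p]}$, where $v^{[p]}$ is the $p$-th power of $v$ as a derivation \cite[\S1.3]{BMR08}. Hence $\theta\alpha=\alpha\theta$ for every $k$-algebra automorphism $\alpha$ of $k[x]$.
\item Let $R$ be a discrete valuation ring of characteristic zero with uniformizer $p$ and residue field $k$. If $a,b\in A_n(R)$ lift $\theta(f),\theta(g)$, then $[a,b]/p$ lifts $-\theta(\{f,g\})$ \cite[\S5.2]{BK05}.
\end{enumerate}

An invertible $A_n(k)$-bimodule $M$ determines a unique $k$-algebra automorphism $\varphi_M$ of $P_n(k)$ such that
\begin{equation}\label{eq:phi}
\theta(\varphi_M(f))\,y=y\,\theta(f)\qquad\text{for all }f\in P_n(k),\ y\in M .
\end{equation}
One has $\varphi_{M\otimes M'}=\varphi_M\varphi_{M'}$ and $\varphi_{[\gamma]}=\theta^{-1}\gamma\theta$, and the construction commutes with extensions of perfect fields.

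\begin{lem}\label{lem:symp}
Let $R$ be as in (3). If $M$ is the reduction of an invertible $A_n(R)$-bimodule $\tilde M$, then $\varphi_M\in\Symp_n(k)$.
\end{lem}

\begin{proof}
Write $\varphi=\varphi_M$ and choose lifts $a,b,a',b'\in A_n(R)$ of $\theta(f),\theta(g),\theta(\varphi f),\theta(\varphi g)$. The operators $y\mapsto a'y-ya$ and $y\mapsto b'y-yb$ map $\tilde M$ into $p\tilde M$. Their commutator, which is $y\mapsto[a',b']y-y[a,b]$, thus maps $\tilde M$ into $p^2\tilde M$. Since $\tilde M$ has no $p$-torsion, we may divide by $p$ and reduce. By (3) this gives $\theta(\{\varphi f,\varphi g\})y=y\theta(\{f,g\})$ for all $y\in M$. Hence $\{\varphi f,\varphi g\}=\varphi\{f,g\}$.
\end{proof}

\section{Forms of affine space with cyclic real fundamental group}

We identify $V=\A^3_\Q$ with the space of traceless matrices
\[
z=\begin{pmatrix}z_1&z_2+z_3\\z_2-z_3&-z_1\end{pmatrix}.
\]
Then $z^2$ is the scalar matrix $N(z)=z_1^2+z_2^2-z_3^2$. Let $\langle\cdot,\cdot\rangle$ be the symmetric bilinear form with $\langle z,z\rangle=N(z)$, and let $S=\{N=1\}\subset V$.

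For an odd integer $d\geq1$, let $T_d$ and $U_{d-1}$ be the Chebyshev polynomials, defined by $T_d(\cos t)=\cos dt$ and $U_{d-1}(\cos t)\sin t=\sin dt$. We put
\[
f_d:V\to V,\qquad f_d(z)=\bigl(T_d(z_1),\ U_{d-1}(z_1)z_2,\ U_{d-1}(z_1)z_3\bigr).
\]
The identity $T_d(z_1)^2-1=U_{d-1}(z_1)^2(z_1^2-1)$ gives
\begin{equation}\label{eq:pell}
N(f_d(z))-1=U_{d-1}(z_1)^2\,(N(z)-1),
\end{equation}
so $f_d$ maps $S$ to itself. Let $X_d$ be the subscheme of $V\times V\times\A^2_\Q$, with coordinates $(z,y,h,w)$, defined by
\begin{equation}\label{eq:X}
N(z)-1=hw,\qquad U_{d-1}(z_1)^2\,w+2\langle f_d(z),y\rangle+hN(y)=1 .
\end{equation}

\begin{prop}\label{prop:X}
One has $X_1\simeq\A^6_\Q$. For every odd $d\geq1$, the scheme $X_d$ becomes isomorphic to $\A^6$ over $\Q(i)$, and $X_d(\R)$ is connected with fundamental group $\Z/d\Z$.
\end{prop}

The proposition follows from Lemmas \ref{lem:split} and \ref{lem:pi1} below.

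\subsection{Description as an affine modification}

Put $u=f_d(z)+hy$, a morphism from $X_d$ to $V$. By \eqref{eq:pell} and \eqref{eq:X}, we have $h=N(u)-1$ on $X_d$. We also write $h$ for the element $N(u)-1$ of the polynomial ring $\Q[u,z]=\OO(V\times V)$. Let $I_d\subset\Q[u,z]$ be the ideal generated by $N(z)-1$ and the three coordinates of $u-f_d(z)$. It is the ideal of the graph
\[
Z_d=\{(f_d(z),z),\ z\in S\}\subset V\times V .
\]

\begin{lem}\label{lem:modif}
The following hold:

a) The subscheme $\{h=0\}\subset X_d$ is a bundle of affine $3$-spaces over $S$, with projection $z$.

b) The morphism $(u,z)$ identifies $\OO(X_d)[h^{-1}]$ with $\Q[u,z,h^{-1}]$, and $\OO(X_d)$ with the subalgebra $\Q[u,z][I_d/h]$.
\end{lem}

\begin{proof}
For $h=0$, the equations \eqref{eq:X} say that $z\in S$ and that $(y,w)$ satisfies an affine equation. Its linear part vanishes nowhere on $S$, because $N(f_d(z))=1$. This proves a).

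After inverting $h$, the first equation gives $w=(N(z)-1)/h$, and we can replace the variables $y$ by $u$, since $y=(u-f_d(z))/h$. The second equation then becomes $h=N(u)-1$. This proves the first half of b). Together with a), it shows that $X_d$ has dimension $6$. So $X_d$ is a complete intersection in $\A^8$, and in particular it is unmixed. As $\{h=0\}$ has dimension $5$, the function $h$ is not a zero divisor. Thus $\OO(X_d)$ is the subalgebra of $\Q[u,z,h^{-1}]$ generated by $u,z,y,w$.
\end{proof}

\subsection{Trivialization over $\Q(i)$}

\begin{lem}\label{lem:split}
One has $X_1\simeq\A^6_\Q$, and $X_d$ is isomorphic to $X_1$ over $\Q(i)$ for every odd $d$.
\end{lem}

\begin{proof}
The ideal $I_1$ is generated by $h$ and the coordinates of $u-z$. So $\OO(X_1)$ is generated by $u$, $z$ and $y=(u-z)/h$. Since $z=u-(N(u)-1)y$, it is generated by the six coordinates of $u$ and $y$, hence is a polynomial ring.

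Let $e=\mathrm{diag}(1,-1)$ and write $d=2l+1$. For $z\in S$, the matrix $ze$ has trace $2z_1$ and determinant $1$. By the Cayley--Hamilton theorem, $(ze)^d=T_d(z_1)+U_{d-1}(z_1)(ze-z_1)$. Using $z^2=e^2=1$, we get
\begin{equation}\label{eq:conj}
f_d(z)=(ze)^de=(ze)^{l}\,z\,(ze)^{-l}\qquad(z\in S).
\end{equation}

The matrix $ie\in\mathrm{SL}_2(\Q(i))$ is a product $(1+\nu_1)\cdots(1+\nu_s)$ of elementary matrices, where $\nu_j^2=0$. For every $z\in V$, whether on $S$ or not, we have $(z\nu_jz)^2=N(z)\,z\nu_j^2z=0$. Hence
\[
g(z)=(1+z\nu_1z)\cdots(1+z\nu_sz)
\]
belongs to $\mathrm{SL}_2(\Q(i)[z])$. On $S$ it equals $i\,zez$.

Let $G(z)=g(z)\,e\,g(z)\,e\cdots\in\mathrm{GL}_2(\Q(i)[z])$ be the alternating product with $l$ factors. On $S$ it is a scalar multiple of $(ze)^l$ if $l$ is even, and of $(ze)^lz$ if $l$ is odd. In both cases \eqref{eq:conj} gives $G(z)zG(z)^{-1}=f_d(z)$ for $z\in S$. Therefore the automorphism
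\[
(u,z)\mapsto\bigl(G(z)\,u\,G(z)^{-1},\,z\bigr)
\]
of $V\times V$, which is defined over $\Q(i)$, maps $Z_1$ onto $Z_d$. It preserves $h=N(u)-1$, and the assertion follows from Lemma \ref{lem:modif} b).
\end{proof}

\subsection{The real locus}

\begin{lem}\label{lem:pi1}
The manifold $X_d(\R)$ is connected, and $\pi_1(X_d(\R))\simeq\Z/d\Z$.
\end{lem}

\begin{proof}
The hyperboloid $S(\R)$ deformation retracts onto the circle $\{z_3=0\}$, on which $f_d$ is the map $(\cos t,\sin t,0)\mapsto(\cos dt,\sin dt,0)$. So $f_d$ acts on $\pi_1(S(\R))\simeq\Z$ as multiplication by $d$.

The variety $X_d$ is smooth by Lemma \ref{lem:split}, and so is its divisor $\{h=0\}$ by Lemma \ref{lem:modif} a). Thus $0$ is a regular value of $h:X_d(\R)\to\R$. The subsets $X^{\pm}=\{\pm h\geq0\}$ are manifolds with common boundary $\Sigma=\{h=0\}$, and $z:\Sigma\to S(\R)$ is a homotopy equivalence. Each of $X^\pm$ is homotopy equivalent to its interior, which by Lemma \ref{lem:modif} b) is
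\[
\{u\in\R^3,\ \pm(N(u)-1)>0\}\times\R^3 .
\]

The set $\{N<1\}$ is star-shaped about the origin, so $X^-$ is contractible. The map $u/\sqrt{N(u)}:X^+\to S(\R)$ is a homotopy equivalence, since its restriction to the interior is one. On $\Sigma$ it coincides with $f_d(z)$. Hence $\pi_1(\Sigma)\to\pi_1(X^+)$ is multiplication by $d$ on $\Z$, and we conclude by van Kampen's theorem.
\end{proof}

\section{A classical limit compatible with complex conjugation}

For an $A_n(K)$-bimodule $M$, we let ${}^cM$ be its base change along $c:K\to K$. It is the additive group $M$ with the actions $a*y*b=c(a)\,y\,c(b)$. This section is devoted to the following result.

\begin{prop}\label{prop:rho}
For every $n\geq1$ there is a group homomorphism $\rho:\Pic(A_n(K))\to\Symp_n(K)$ such that:

a) $\rho({}^cM)=c\,\rho(M)\,c$ for every $M$,

b) $\rho([\alpha])=\alpha$ for every $K$-algebra automorphism $\alpha$ of $K[x]$,

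c) $\rho([\tau\gamma\tau])=\varepsilon\,\rho([\gamma])\,\varepsilon$ for every $\gamma\in\Aut(A_n(K))$.
\end{prop}

\subsection{Choice of primes}

Write $K$ as an increasing union of finite Galois extensions $K_j$ of $\Q$. By Chebotarev's theorem, $K_j$ has an unramified prime $\mathfrak p_j$, of odd residue characteristic $p_j>j$, whose Frobenius element is $c|_{K_j}$. Let $k_j$ be an algebraic closure of its residue field, and let $\pi_j$ be the reduction map from the local ring of $\mathfrak p_j$ to $k_j$. Every finitely generated subring of $K$ is contained in the domain of $\pi_j$ for all large $j$, and
\begin{equation}\label{eq:frob}
\pi_j(c(a))=\pi_j(a)^{p_j}.
\end{equation}

Fix a non-principal ultrafilter on the set of indices $j$, and let $\Omega$ be the corresponding ultraproduct of the fields $k_j$. It is an algebraically closed field of characteristic zero. We call the class in $\Omega$ of a sequence $(a_j)$ its \emph{limit}, and we embed $K$ in $\Omega$ by sending $a$ to the limit of the $\pi_j(a)$. A sequence of polynomials of bounded degree has a coefficientwise limit, and polynomial identities pass to the limit.

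We now fix an invertible $A_n(K)$-bimodule $M$. By Lemma \ref{lem:spread}, it has a model over a finitely generated subring of $K$. For large $j$, this model reduces to an invertible $A_n(k_j)$-bimodule $M_j$. We put $\varphi_j=\varphi_{M_j}$, which lies in $\Symp_n(k_j)$ by Lemma \ref{lem:symp}. A different model changes only finitely many $\varphi_j$. In what follows $j$ is always sufficiently large, and $p$ stands for $p_j$.

\subsection{Bounding the degrees}

We study $M_j$ through its support over the center, the $p$-support of \cite{Ko09,Bi19}. The degree bound of Lemma \ref{lem:degree} is a simple instance of those in \cite{Bi19}.

Put $m=2n$ and $E=\mathrm{Spec}(P_n)\simeq\A^m$, and give $E\times E$ the standard symplectic structure on the first factor and its opposite on the second. Then $W=A_n\otimes A_n^{\mathrm{op}}$ is the Weyl algebra of rank $m$ generated by the lifts $\hat\ell$ of the linear forms $\ell$ on $E\times E$, and $M$ is a left $W$-module.

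\begin{lem}\label{lem:conn}
There are linear Darboux coordinates $q_1,\dots,q_m,\eta_1,\dots,\eta_m$ on $E\times E$, defined over $K$, and an isomorphism $M\simeq K[q]^r$ under which $\hat q_i$ acts by multiplication by $q_i$ and $\hat\eta_i$ acts as $\partial/\partial q_i+\Gamma_i$, for some matrices $\Gamma_i\in M_r(K[q])$.
\end{lem}

\begin{proof}
Filter $A_n$ and $W$ by total degree in the generators. Let $M^0\subset M$ be a finite-dimensional subspace which generates $M$ as a left $A_n$-module. There is an integer $a\geq1$ such that $M^0A_n^{\leq1}\subset A_n^{\leq a}M^0$. Hence $W^{\leq s}M^0\subset A_n^{\leq as}M^0$, and the dimension of this space is $O(s^m)$. The associated graded module $\gr M$ of the filtration $W^{\leq s}M^0$ is finitely generated over $\OO(E\times E)$, and is therefore supported on a cone of dimension at most $m$.

The group $\mathrm{Sp}_{2m}$ acts transitively on $\mathbb P^{2m-1}$, and $2(m-1)<2m-1$. So a general Lagrangian subspace meets this cone only at the origin. Choose Darboux coordinates in which this subspace is $\{q=0\}$. Then $\gr M/(q)\gr M$ is finite-dimensional, so $\gr M$ and $M$ are finitely generated over $K[q]$. The $\hat\eta_i$ define a connection on $M$. Hence $M$ is projective over $K[q]$, and free by the Quillen--Suslin theorem.
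\end{proof}

This isomorphism of finitely presented $W$-modules is defined over a finitely generated subring of $K$. Thus $M_j\simeq k_j[q]^r$, with the connection given by the reductions of the $\Gamma_i$. We fix an integer $C\geq1$ bounding the degrees of the entries of the $\Gamma_i$.

Let $g_j:E\to E$ be the polynomial map with $g_j^*=\varphi_j$, and let $L_j\subset E\times E$ be its graph. Identify $\OO(E\times E)$ with the center of $W$ over $k_j$ by $\theta\otimes\theta$. By \eqref{eq:phi}, and because $M_j$ is a faithful left $A_n(k_j)$-module, the annihilator of $M_j$ in the center is exactly the ideal of $L_j$.

For a nonzero $v\in\Z^m$, put $\eta_v=\sum v_i\eta_i$. The corresponding central element is $\hat\eta_v^{\,p}$. It acts on $M_j$ by a matrix $\Psi_{v,j}\in M_r(k_j[q])$ whose entries have degree at most $pC$. Since it commutes with the connection, we have $\partial\Psi_{v,j}/\partial q_i=[\Psi_{v,j},\Gamma_i]$. So all partial derivatives of the coefficients of its characteristic polynomial vanish, and we can write
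\begin{equation}\label{eq:chi}
\det(T^p-\Psi_{v,j})=\chi_{v,j}(q,T)^p .
\end{equation}
Here $\chi_{v,j}\in k_j[q,T]$ is monic of degree $r$ in $T$, and the coefficient of $T^{r-i}$ has degree at most $iC$. The central element corresponding to $\chi_{v,j}(q,\eta_v)$ acts on $M_j$ as the characteristic polynomial of $\Psi_{v,j}$ evaluated at $\Psi_{v,j}$, that is, as zero. Hence
\begin{equation}\label{eq:vanish}
\chi_{v,j}(q,\eta_v)=0\quad\text{on }L_j .
\end{equation}

\begin{lem}\label{lem:degree}
The degrees of the $g_j$ are bounded independently of $j$.
\end{lem}

\begin{proof}
Let $v$ run through the standard basis of $\Z^m$. The $m$ equations \eqref{eq:vanish} have degree at most $rC$, and their common zero set is finite over $\mathrm{Spec}(k_j[q])$. Since $L_j$ has dimension $m$, it is an irreducible component of this set. By B\'ezout's inequality, $\deg L_j\leq(rC)^m$. The graph of a coordinate function of $g_j$ is a hypersurface in $\A^{m+1}$ whose degree is the degree of that function. It is a linear projection of $L_j$, and such projections do not increase the degree (see \cite{He83} for both facts on degrees).
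\end{proof}

The same bound holds for the inverse bimodule. So the $\varphi_j$ have a limit $\varphi\in\Symp_n(\Omega)$. Let $g$ be the corresponding polynomial map and $L$ its graph, which is a Lagrangian subvariety of $E\times E$ over $\Omega$. The $\chi_{v,j}$ have a limit $\chi_v\in\Omega[q,T]$, which is monic in $T$, and $\chi_v(q,\eta_v)=0$ on $L$. In particular the projection $q:L\to\A^m_\Omega$ is finite, and surjective by dimension.

\subsection{Asymptotics along lines}

Let $\mathbb L=\bigcup_b\Omega((t^{-1/b}))$ be the algebraically closed field of Puiseux series at infinity. We write $O(t^a)$ for a series all of whose exponents are at most $a$.

\begin{lem}\label{lem:asymp}
Let $v\in\Z^m$ be nonzero. Every root of $\chi_v(tv,T)$ in $\mathbb L$ has the form $\lambda+O(t^{-1})$, where $\lambda$ is a finite sum of rational powers of $t$ with coefficients in $K$.
\end{lem}

\begin{proof}
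The substitution $q=tv$ turns $\hat\eta_v$ into the operator $\nabla=d/dt+\Gamma$, where $\Gamma=\sum v_i\Gamma_i(tv)$. By the Turrittin--Levelt theorem \cite{Le75}, there exist an integer $b\geq1$, Laurent polynomials $\lambda_1,\dots,\lambda_r\in K[t^{\pm1/b}]$ and a matrix $G\in\mathrm{GL}_r(K((t^{-1/b})))$ such that
\begin{equation}\label{eq:TL}
G^{-1}\Gamma G+G^{-1}\frac{dG}{dt}=\mathrm{diag}(\lambda_1,\dots,\lambda_r)+O(t^{-1}).
\end{equation}
We may assume that $r!$ divides $b$. Condition \eqref{eq:TL} is open for the $t^{-1}$-adic topology, so we may also truncate $G$ and assume that its entries are Laurent polynomials. For large $j$, the leading coefficient of $\det G$ has nonzero reduction, and \eqref{eq:TL} remains valid over $F_j=k_j((t^{-1/b}))$. We give $F_j$ its usual absolute value, with $|t|>1$, and $F_j^r$ the maximum norm in the basis formed by the columns of $G$.

Assume that $p>b(C+1)$. Then $p>r$, so every extension of $k_j((t^{-1}))$ of degree at most $r$ is tamely ramified and embeds in $F_j$. Thus $\chi_{v,j}(tv,T)$ splits over $F_j$. Let $\zeta$ be a root. The bounds on the coefficients of $\chi_{v,j}$ give $|\zeta|\leq|t|^C$. We claim that
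\begin{equation}\label{eq:claim}
|\zeta-\lambda_\nu|\leq|t|^{-1}\quad\text{for some }\nu .
\end{equation}

Suppose not. We have $|df/dt|\leq|t|^{-1}|f|$ for all $f\in F_j$. So \eqref{eq:TL} implies that $|(\nabla-\zeta)y|>|t|^{-1}|y|$ for every nonzero $y\in F_j^r$, and by iteration
\begin{equation}\label{eq:lower}
|(\nabla-\zeta)^py|>|t|^{-p}|y| .
\end{equation}
On the other hand, $\nabla^p$ is the $F_j$-linear operator $\Psi_{v,j}(tv)$. By \eqref{eq:chi}, it has an eigenvector $y$ with eigenvalue $\zeta^p$. Jacobson's formula reads
\[
(\nabla-\zeta)^p=\nabla^p-\zeta^p-\zeta^{(p-1)},
\]
where $\zeta^{(p-1)}$ is the $(p-1)$-th derivative. Hence $(\nabla-\zeta)^py=-\zeta^{(p-1)}y$. Now the $(p-1)$-th derivative of $t^{a/b}$ vanishes unless $a\equiv-b\pmod p$. The monomials $t^{a/b}$ occurring in $\zeta$ satisfy $a\leq bC<p-b$, so only those with $a\leq-b$ contribute. Thus $|\zeta^{(p-1)}|\leq|t|^{-p}$. This contradicts \eqref{eq:lower} and proves \eqref{eq:claim}.

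Number the roots $\zeta_{1,j},\dots,\zeta_{r,j}$. They are all $O(t^C)$, so each sequence $(\zeta_{i,j})_j$ has a coefficientwise limit $\zeta_i\in\Omega((t^{-1/b}))$, and these limits are compatible with sums and products. Hence $\chi_v(tv,T)=\prod_i(T-\zeta_i)$. For each $i$, the index $\nu$ in \eqref{eq:claim} can be taken constant on a set belonging to the ultrafilter. So $\zeta_i=\lambda_\nu+O(t^{-1})$.
\end{proof}

\subsection{Algebraicity of the limit}

\begin{lem}\label{lem:alg}
The coefficients of $\varphi$ belong to $K$.
\end{lem}

\begin{proof}
Let $\delta$ be a derivation of $\Omega$. It vanishes on $K$, and an element killed by every such $\delta$ lies in $K$. We let $\delta$ act on polynomials and on Puiseux series through their coefficients. It suffices to show that $\delta g=0$.

Parametrize $L$ by $s\mapsto(s,g(s))$, $s\in\A^m$, and regard the $q_i$ and $\eta_i$ as polynomials in $s$. Since $L$ is Lagrangian, $\sum d\eta_i\wedge dq_i=0$. Applying $\delta$ to this identity shows that the polynomial $1$-form
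\[
\beta=\sum_i\bigl((\delta\eta_i)\,dq_i-(\delta q_i)\,d\eta_i\bigr)
\]
is closed. So $\beta=dH$ for some $H\in\Omega[s]$. We will show that $H$ is constant.

Let $v\in\Z^m$ be nonzero, let $a\in\mathbb L^m$ be any point with $q(a)=tv$, and put $a'=da/dt$. Every $f\in\Omega[s]$ satisfies $\delta(f(a))=(\delta f)(a)+df(\delta a)$, the differential being taken at $a$. Moreover $\delta(q_i(a))=0$ and $dq_i(a')=v_i$. Therefore
\[
\frac{d}{dt}H(a)=\beta(a')=\delta(\eta_v(a))-\sum_i(d\eta_i\wedge dq_i)(\delta a,a')=\delta(\eta_v(a)).
\]
Since $\eta_v(a)$ is a root of $\chi_v(tv,T)$, Lemma \ref{lem:asymp} shows that the right hand side is $O(t^{-1})$. Hence $H(a)=O(1)$.

The extension $\Omega[q]\subset\Omega[s]$ is finite, so the minimal polynomial $\mu(q,T)$ of $H$ over $\Omega(q)$ lies in $\Omega[q,T]$. Every homomorphism $\Omega[q,H]\to\mathbb L$ extends to $\Omega[s]$. So every root of $\mu(tv,T)$ is of the form $H(a)$ with $a$ as above, and is $O(1)$. The coefficients of $\mu(tv,T)$ are polynomials in $t$, and are therefore constant. As this holds for all $v$, the polynomial $\mu$ does not depend on $q$. Thus $H$ is algebraic over $\Omega$, hence constant, and $\beta=0$.

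The coordinates $(q,\eta)$ are defined over $K$, so $(\delta q,\delta\eta)$ are the coordinates of the vector $(0,\delta g)$ of $E\times E$. The vanishing of $\beta$ means that this vector is symplectically orthogonal to the tangent space of $L$ at each point. In other words, $(\delta g)(s)$ is orthogonal in $E$ to the image of the differential of $g$ at $s$. This image is all of $E$, so $\delta g=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rho}]
Define $\rho(M)$ as the limit $\varphi$ of the $\varphi_{M_j}$. It belongs to $\Symp_n(K)$ by Lemma \ref{lem:alg}, applied to $M$ and to its inverse. Multiplicativity and properties b) and c) hold over $k_j$ for all large $j$ by \S\ref{sub:charp}, and they pass to the limit.

By \eqref{eq:frob}, the bimodule $({}^cM)_j$ is the base change of $M_j$ along the Frobenius automorphism of $k_j$. So the coefficients of $\varphi_{({}^cM)_j}$ are the $p_j$-th powers of those of $\varphi_{M_j}$. If a sequence $(a_j)$ has limit $a\in K$, then $a_j=\pi_j(a)$ on a set belonging to the ultrafilter. By \eqref{eq:frob} again, the sequence $(a_j^{p_j})$ has limit $c(a)$. This proves a).
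\end{proof}

\section{Real forms of the Weyl algebra}

\begin{notation}\label{nota}
Let $n\geq6$. For odd $d\geq1$, we put $Y_d=X_d\times\A^{n-6}_\Q$, and we let $B_d=\D(Y_d)$ be its ring of differential operators. Using Proposition \ref{prop:X}, we fix an isomorphism $\OO(Y_d)\otimes\Q(i)\simeq\Q(i)[x]$. It carries $\mathrm{id}\otimes c$ to $\sigma_d=\alpha_d\,c$, for some $\Q(i)$-algebra automorphism $\alpha_d$ of $\Q(i)[x]$.
\end{notation}

The formation of differential operators and of their symbols commutes with extension of the ground field. We thus obtain identifications
\[
B_d\otimes K=A_n(K),\qquad\OO(T^*Y_d)\otimes K=P_n(K).
\]
Under both of them $\mathrm{id}\otimes c$ becomes $\sigma_d=\alpha_d\,c$, where $\alpha_d$ acts as in \S\ref{sub:symbols}.

\begin{lem}\label{lem:classical}
If there is a $K$-algebra automorphism $\varphi$ of $P_n(K)$ such that $\sigma_d\varphi=\varphi\sigma_{d'}$, then $d=d'$.
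\end{lem}

\begin{proof}
The automorphism $\varphi$ maps the fixed ring of $\sigma_{d'}$ onto that of $\sigma_d$. So $T^*Y_d$ and $T^*Y_{d'}$ are isomorphic over $K_0$, and their real loci are homeomorphic. These loci are the total spaces of vector bundles over $X_d(\R)$ and $X_{d'}(\R)$. By Proposition \ref{prop:X}, their fundamental groups have orders $d$ and $d'$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:1}}

Assertion a) follows from Proposition \ref{prop:X}. It implies in particular that $B_d$ is finitely presented over $\Q$, since this property descends along finite field extensions.

For b), suppose that $B_d\otimes F$ and $B_{d'}\otimes F$ are Morita equivalent for some formally real field $F$. By Lemma \ref{lem:spread}, the same holds with $F$ replaced by a finitely generated $\Q$-subalgebra. By the transfer principle, this subalgebra admits a homomorphism to $K_0$. So there is an invertible $(B_d\otimes K_0,B_{d'}\otimes K_0)$-bimodule $M_0$.

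Then $M=M_0\otimes_{K_0}K$ is an invertible $A_n(K)$-bimodule, and the bijection $J=\mathrm{id}\otimes c$ of $M$ satisfies $J(ayb)=\sigma_d(a)J(y)\sigma_{d'}(b)$. Viewed as a map ${}^cM\to M$, it satisfies $J(a*y*b)=\alpha_d(a)J(y)\alpha_{d'}(b)$. This means that
\[
{}^cM=[\alpha_d]^{-1}\cdot M\cdot[\alpha_{d'}]\quad\text{in }\Pic(A_n(K)).
\]
Put $\varphi=\rho(M)$. By Proposition \ref{prop:rho} a) and b), we get $c\varphi c=\alpha_d^{-1}\varphi\,\alpha_{d'}$, that is, $\sigma_d\varphi=\varphi\sigma_{d'}$. Lemma \ref{lem:classical} gives $d=d'$.\qed

\section{Examples and applications}

\subsection{Explicit description of the algebras $B_d$}

Take $n=6$. Let $A_6(\Q)$ be the Weyl algebra in the variables $u_1,u_2,u_3,z_1,z_2,z_3$, and let $h=u_1^2+u_2^2-u_3^2-1$. By Lemma \ref{lem:modif}, $B_d$ is the subalgebra of $A_6(\Q)[h^{-1}]$ consisting of the operators which preserve $\OO(X_d)\subset\Q[u,z,h^{-1}]$, and $B_d[h^{-1}]=A_6(\Q)[h^{-1}]$. In particular, all the $B_d$ have the Weyl skew field over $\Q$ as their division ring of fractions.

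\begin{example}
For $d=3$, the ring $\OO(X_3)$ is generated over $\Q[u,z]$ by the four fractions
\[
\frac{z_1^2+z_2^2-z_3^2-1}{h},\quad\frac{u_1-4z_1^3+3z_1}{h},\quad\frac{u_2-(4z_1^2-1)z_2}{h},\quad\frac{u_3-(4z_1^2-1)z_3}{h}.
\]
The real differential operators on this ring form an $\R$-algebra whose complexification is $A_6(\C)$, but which is not Morita equivalent to $A_6(\R)$.
\end{example}

\subsection{Proof of Theorem \ref{thm:2}}

We keep Notation \ref{nota}. The anti-automorphism $\tau$ fixes functions and sends a derivation $v$ to $-v-\mathrm{div}(v)$. The automorphism $\alpha_d$ has constant Jacobian determinant, so it commutes with the divergence, and hence with $\tau$. Since $c$ also commutes with $\tau$, the map $\tau\sigma_d$ is a $*$-structure on $A_n(\C)$. We show that these $*$-structures are pairwise non-conjugate.

Suppose that $\tau\sigma_d\gamma=\gamma\tau\sigma_{d'}$ for some $\gamma\in\Aut(A_n(\C))$. Once the degrees of $\gamma$ and $\gamma^{-1}$ are fixed, the existence of such a $\gamma$ is expressed by finitely many polynomial equations over $\Q$ in the real and imaginary parts of their coefficients. By the transfer principle, we may thus assume that $\gamma\in\Aut(A_n(K))$. The relation can be rewritten as
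\[
\alpha_d\,(c\gamma c)=(\tau\gamma\tau)\,\alpha_{d'} .
\]
Put $\varphi=\rho([\gamma])$. Since $[c\gamma c]={}^c[\gamma]$, Proposition \ref{prop:rho} gives $\alpha_d\,c\varphi c=\varepsilon\varphi\varepsilon\,\alpha_{d'}$, that is,
\[
(\varepsilon\sigma_d)\,\varphi=\varphi\,(\varepsilon\sigma_{d'}).
\]

Let $\kappa$ be the $K$-algebra automorphism of $P_n(K)$ which fixes $x$ and multiplies $\xi$ by $i$. Then $\kappa^2=\varepsilon$. Since $\sigma_d$ is antilinear and preserves the grading by the degree in $\xi$, we have $\sigma_d\kappa^{-1}=\kappa\sigma_d$. Hence $\varepsilon\sigma_d=\kappa\sigma_d\kappa^{-1}$, and similarly for $d'$. So Lemma \ref{lem:classical} applies to $\kappa^{-1}\varphi\kappa$, and $d=d'$.\qed

\end{document}
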